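\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{rmk}{\par\medskip\noindent{\bf Remark}\ }{\hfill $\Box$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathfrak s}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Cyclic covers and mock monopole classes]{Cyclic covers and mock monopole classes on connected sums of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A mock monopole class of a closed oriented 4-manifold is a second cohomology class which obeys, for every Riemannian metric, the curvature estimates that a solution of the Seiberg-Witten equations would impose.

We produce such classes on connected sums of any number of irregular K\"ahler surfaces of nonnegative Kodaira dimension, with no congruence condition on the Betti numbers.

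The main application is the value of the Yamabe invariant of every connected sum of irregular complex surfaces outside class VII with at least one summand of general type. Earlier methods allowed at most four summands of general type. We also obstruct Einstein metrics, and prove a Thom conjecture for connected sums of holomorphic curves.
\end{abstract}
\maketitle

\section{Introduction}
Consider a smooth closed oriented 4-manifold $X$ with $b_2^+(X)>1$, and a Spin$^c$ structure on it with first Chern class $a$. One calls $a$ a \emph{monopole class} when no Riemannian metric is without a solution of the Seiberg-Witten equations
$$D_A\Phi=0,\qquad F_A^+=\Phi\otimes\Phi^*-\frac{|\Phi|^2}{2}\,\mathrm{Id}.$$
C. LeBrun showed that such a class constrains the curvature of every metric on $X$:
\begin{align}
\int_X s_-^2\,d\mu&\ \geq\ 32\pi^2(a^+)^2,\label{E1}\\
\int_X (s-\sqrt6\,|W_+|)^2\,d\mu&\ \geq\ 72\pi^2(a^+)^2.\label{E2}
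\end{align}
Here $s$ is the scalar curvature, $s_-=\min(s,0)$, $W_+$ is the self-dual Weyl curvature, and $a^+$ is the self-dual part of the harmonic representative of $a$. The first estimate gives access to the \emph{Yamabe invariant}
$$Y(X)=\sup_{[g]}\ \inf_{g\in[g]}\ \frac{\int_X s_g\,d\mu_g}{\mathrm{Vol}(X,g)^{1/2}},$$
where $[g]$ runs over conformal classes. For a compact complex surface $M$, let $c(M)$ be $c_1^2$ of the minimal model if $M$ is of general type, and $0$ otherwise. Then $Y(M)=-4\pi\sqrt{2c(M)}$ for every $M$ of general type \cite{L1}.

For a connected sum of such surfaces, an inequality of O. Kobayashi \cite{Kob} gives
\begin{equation}\label{kob}
Y(M_1\#\cdots\#M_k)\ \geq\ -4\pi\sqrt{2\big(c(M_1)+\cdots+c(M_k)\big)},
\end{equation}
and the problem is to decide whether equality holds. The Seiberg-Witten invariants vanish once $k\geq2$. Using the refinement of Bauer and Furuta \cite{BF,Bau}, Ishida and LeBrun \cite{IL} proved equality for $k\leq4$ when each summand has $b_1=0$ and $b_2^+\equiv3$ mod 4, with one more congruence if $k=4$. Ishida and Sasahira \cite{IS} treated certain summands with $b_1>0$, such as products of two curves of odd genus, for $k\leq3$. Ishida, Matsuo and Nakamura \cite{IMN} allowed many summands of a special kind, but only one of general type. The bound on $k$ is built into the method of \cite{IL}, since the stable cohomotopy class used there vanishes for five or more summands \cite{Bau}. To our knowledge, equality in (\ref{kob}) was not known in a single case with five summands of general type.

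C. Sung \cite{S1} found a way past this vanishing: ask for solutions only for metrics invariant under a finite group. When $\Z_k$ cyclically permutes $k$ copies of $M$ attached to a suitable manifold $N$ with $b_2^+(N)=0$, he showed that invariant metrics do carry solutions, however large $k$ is. This determines the $\Z_k$-equivariant Yamabe invariant \cite{S2}. (See \cite{Bar} for later gluing formulas of this type.) It gives no information on metrics without symmetry.

Our starting point is that Sung's restriction to invariant metrics costs nothing on a covering space. If every summand has $b_1>0$, then any metric on the connected sum lifts to a $\Z_d$-invariant metric on a $d$-fold cyclic cover in which each summand stays connected. The deck group acts freely, so Sung's invariant itself still vanishes. But the curvature integrals of an invariant metric are spread evenly over $d$ fundamental domains, and we can afford to sacrifice one of them. We use that one to join all the summands into a single symplectic manifold. What remains of the connected sum is a summand with $b_2^+=0$, which is absorbed as in \cite{S1}. Letting $d\to\infty$ recovers the sharp estimates downstairs.

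Making a bounded change in a long cyclic cover is a device of P. Kronheimer \cite{Kr}, who applied it to the product of a circle and a 3-manifold. It was taken up by Albanese and L\-eBrun \cite{AL}. The following term is theirs, although they require only (\ref{E1}).

\begin{defn}
Let $X$ be a smooth closed oriented 4-manifold. A class $a\in H^2(X;\R)$ is a \emph{mock monopole class} if (\ref{E1}) and (\ref{E2}) hold for every Riemannian metric on $X$.
\end{defn}

We call a compact complex surface \emph{irregular} if $b_1>0$, and \emph{virtually irregular} if it has an irregular finite unramified cover. Our main result is the following.

\begin{thm}\label{main}
Let $M_1,\dots,M_k$, for any $k\geq1$, be virtually irregular compact K\"ahler surfaces of nonnegative Kodaira dimension. Let $N$ be a smooth closed oriented 4-manifold with $b_2^+(N)=0$, and $\s_N$ a Spin$^c$ structure on it with $c_1^2(\s_N)=-b_2(N)$.

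Then for every choice of signs,
$$\pm c_1(M_1)\pm\cdots\pm c_1(M_k)+c_1(\s_N)$$
is a mock monopole class of $M_1\#\cdots\#M_k\#N$.
\end{thm}

The method settles the above problem for all irregular surfaces of general type, and allows further summands.

\begin{thm}\label{yamabe}
Let $M_1,\dots,M_k$ be virtually irregular compact complex surfaces, none of class VII and at least one of general type. Let $N$ be a smooth closed oriented 4-manifold with $b_2^+(N)=0$ and $Y(N)\geq0$, for example $S^4$. Then
$$Y(M_1\#\cdots\#M_k\#N)=-4\pi\sqrt{2\big(c(M_1)+\cdots+c(M_k)\big)}.$$
\end{thm}

For instance, the connected sum of $k$ copies of a product of two curves of genus 2 has Yamabe invariant $-16\pi\sqrt k$. We will see that it has no Einstein metric for $k\geq4$.

The last section turns to differential topology. In a K\"ahler surface, a smooth holomorphic curve of positive self-intersection minimizes the genus in its homology class \cite{KM,MST}. Connected sums of such curves need not do so, as G. Mikhalkin \cite{Mik} showed in sums of copies of $\mathbb CP_2$. Even where a Bauer-Furuta invariant is nonzero, the usual adjunction inequality misses the genus of a $k$-fold sum by $k-1$. For irregular surfaces we obtain the exact answer.

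\begin{thm}\label{thom}
Let $M_1,\dots,M_k$ be irregular compact K\"ahler surfaces of nonnegative Kodaira dimension, and $C_i\subset M_i$ smooth connected holomorphic curves with $C_i\cdot C_i>0$.

Then every smoothly embedded closed connected oriented surface in $M_1\#\cdots\#M_k$ representing $[C_1]+\cdots+[C_k]$ has genus at least $g(C_1)+\cdots+g(C_k)$. Thus $C_1\#\cdots\#C_k$ has minimal genus.
\end{thm}

The proofs need infinite fundamental groups, and the problem for simply connected summands remains open. We also do not know whether the classes in Theorem \ref{main} are genuine monopole classes.

\section{Mock monopole classes}
Closed 4-manifolds are assumed to be smooth and connected, and $\chi$ and $\tau$ denote the Euler characteristic and the signature. Given a metric, $\|u\|$ is the $L^2$-norm of the harmonic representative of $u\in H^2(X;\R)$, so that $(u^+)^2=\|u^+\|^2$ and $u^2=\|u^+\|^2-\|u^-\|^2$.

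\begin{thm}[LeBrun; see \cite{L3,IL}]\label{lebrun}
On a closed oriented 4-manifold with $b_2^+>1$, every monopole class is a mock monopole class.
\end{thm}

If $b_2^+(N)=0$, Donaldson's theorem \cite{Don} diagonalizes the intersection form of $N$. Hence a Spin$^c$ structure $\s_N$ with $c_1^2(\s_N)=-b_2(N)$ always exists, and its conjugate has the same property. The next lemma is known. Its proof is that of \cite[Proposition 6]{IL}, whose equivariant form is in \cite[Section 5]{S1}.

\begin{lem}\label{absorb}
Let $S$ be a closed symplectic 4-manifold with $b_2^+(S)>b_1(S)+1$, and let $(N,\s_N)$ be as in Theorem \ref{main}. Then $c_1(S)+c_1(\s_N)$ is a monopole class of $S\#N$.
\end{lem}
\begin{proof}
The canonical Spin$^c$ structure of $S$ has Seiberg-Witten invariant $\pm1$ by \cite{Tau}. Since $b_2^+(S)>b_1(S)+1$, its Bauer-Furuta invariant $BF_S$ is nonzero \cite{BF}. By \cite{Bau}, $BF_{S\#N}=BF_S\wedge BF_N$.

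The Dirac operator of $\s_N$ has index $(c_1^2(\s_N)-\tau(N))/8=0$. Over one point of the Picard torus of $N$, the monopole map is an isomorphism on the $S^1$-fixed set because $b_2^+(N)=0$, so it represents the identity class. Therefore $BF_{S\#N}$ restricts to $BF_S$ over $Pic(S)\times\{pt\}$, and is nonzero. A nonzero Bauer-Furuta invariant forces a solution for every metric \cite[Proposition 6]{IL}.
\end{proof}

\begin{lem}\label{average}
If $u+e$ and $u-e$ are mock monopole classes of $X$, then every metric satisfies
$$\int_X s^2d\mu\geq32\pi^2u^2\qquad\text{and}\qquad\int_X(s-\sqrt6|W_+|)^2d\mu\geq72\pi^2u^2.$$
\end{lem}
\begin{proof}
We have $\|(u+e)^+\|^2+\|(u-e)^+\|^2\geq2\|u^+\|^2\geq2u^2$.
\end{proof}

\begin{lem}\label{covers}
{\rm(1)} If the pull-back of $a\in H^2(X;\R)$ to a finite cover is a mock monopole class, then so is $a$.

{\rm(2)} Let $X$ be a connected sum of closed 4-manifolds $X_j$, and let $\tilde X_j\to X_j$ be orientable finite covers. Then $X$ has an orientable finite cover which is a connected sum of copies of the $\tilde X_j$ and of $S^1\times S^3$. For each $j$, the degrees of the copies of $\tilde X_j$ add up to the degree of this cover.
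\end{lem}
\begin{proof}
Pulling back a metric multiplies both sides of (\ref{E1}) and (\ref{E2}) by the degree, which proves (1).

For (2), let $n$ be a common multiple of the degrees $n_j$ of the given covers. Take $n/n_j$ copies of $\tilde X_j$, and remove the preimages of the balls used for the connected sum. Each neck sphere of $X$ now has $n$ lifts on either side. Match them by any bijection and take a connected component. If it is not orientable, pass to its orientation cover, to which all the pieces lift. The result consists of punctured copies of the $\tilde X_j$ glued along 3-spheres in the pattern of a connected graph, and each edge outside a spanning tree contributes one $S^1\times S^3$.
\end{proof}

\section{Connected sums and cyclic covers}\label{sec:sums}

We first prove a symplectic version of Theorem \ref{main}.

\begin{defn}
A closed symplectic 4-manifold $(M,\omega)$ is \emph{admissible} if $\chi(M)+\tau(M)\geq0$, and there exist a surjection $\varphi:\pi_1(M)\to\Z$ and a closed connected embedded symplectic surface $\Sigma\subset M$ of positive genus such that $\Sigma\cdot\Sigma=0$ and $\varphi$ vanishes on $\pi_1(\Sigma)$.
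\end{defn}

\begin{thm}\label{symp}
Let $(M_1,\omega_1),\dots,(M_k,\omega_k)$ be admissible, and let $(N,\s_N)$ be as in Theorem \ref{main}. Then
$$a:=c_1(M_1,\omega_1)+\cdots+c_1(M_k,\omega_k)+c_1(\s_N)$$
is a mock monopole class of $X:=M_1\#\cdots\#M_k\#N$.
\end{thm}

The proof occupies the rest of this section, and begins with a general construction. Suppose that $\varphi:\pi_1(X)\to\Z$ is onto, and that $R\subset X$ is a compact submanifold of codimension zero on each of whose components $\varphi$ vanishes. Let $V$ be a compact oriented 4-manifold with an identification $\partial V=\partial R$, and put
$$X^*=(X-\Int R)\cup V.$$
Let $X_d\to X$ be the cyclic cover defined by $\varphi$ mod $d$. Choose \emph{one} lift of each component of $R$, denote the union of these lifts again by $R$, and put
$$X_d^*=(X_d-\Int R)\cup V.$$

We say that a tensor field $T$ on $X$ and a tensor field $T^*$ on $X^*$ \emph{match} if they agree on $X-\Int R$. They then define a smooth tensor field $T_d$ on $X_d^*$, equal to $T^*$ on $V$ and to the pull-back of $T$ elsewhere. For matching continuous 4-forms $\nu$ and $\nu^*$ we have
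\begin{equation}\label{count}
\int_{X_d^*}\nu_d=(d-1)\int_X\nu+\int_{X^*}\nu^*=d\int_X\nu+O(1).
\end{equation}
Here and below, $O(\cdot)$ refers to $d\to\infty$ with all other data fixed.

We now specify $\varphi$, $R$ and $V$. Let $\varphi_i$ and $\Sigma_i$ be given by the admissibility of $M_i$. Form $X$ by removing $k$ balls from $N$ and attaching the punctured $M_i$, with the punctures away from the $\Sigma_i$. Let $\varphi$ be $\varphi_i$ on $\pi_1(M_i)$ and zero on $\pi_1(N)$. The set $R$ will be the union of tubular neighborhoods $R_i=\Sigma_i\times D^2$.

To build $V$ we use the symplectic sum \cite[Theorem 1.4]{Gom}. Given two closed symplectic 4-manifolds containing symplectic surfaces of the same genus and area with trivial normal bundles, one removes tubular neighborhoods and glues the boundaries by a map of circle bundles. The result has a symplectic form which equals the given ones outside arbitrarily small neighborhoods of the surfaces.

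\begin{lem}\label{connector}
There is a closed symplectic 4-manifold $Z$ with $\chi(Z)+\tau(Z)=8$ which contains the $(\Sigma_i,\omega_i|_{\Sigma_i})$ as disjoint symplectic surfaces with trivial normal bundles, and contains tori $D_i$ with $D_i\cdot\Sigma_j=\delta_{ij}$.
\end{lem}
\begin{proof}
Take a nonseparating simple closed curve $\gamma_i\subset\Sigma_i$, and a closed 1-form $\lambda_i$ on $\Sigma_i$ whose restriction to $\gamma_i$ has no zero. With coordinates $(x,y)$ on $T^2=\R^2/\Z^2$, the closed form
\begin{equation}\label{form}
\omega_i|_{\Sigma_i}+dx\wedge dy+\lambda_i\wedge dx
\end{equation}
on $\Sigma_i\times T^2$ has square $2\,\omega_i|_{\Sigma_i}\wedge dx\wedge dy$, so it is symplectic. The surface $\Sigma_i\times\{0\}$ and the torus $T_i=\gamma_i\times\{y=\frac12\}$ are disjoint and symplectic, with trivial normal bundles.

Take $k$ regular fibers of an elliptic $K3$ surface with a K\"ahler form, and scale $\lambda_i$ so that $T_i$ has the area of a fiber. Let $Z$ be the symplectic sum of this $K3$ surface with all the $\Sigma_i\times T^2$, the $i$-th fiber being glued to $T_i$. Then $\chi(Z)=24$ and $\tau(Z)=-16$. For $D_i$ we take $\{q\}\times T^2$, where $q$ is any point of $\Sigma_i$ outside a thin annulus around $\gamma_i$.
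\end{proof}

Let $S_1$ be the symplectic sum of $Z$ with all the $M_i$ along the $\Sigma_i$. We can write
$$S_1=V\cup\coprod_{i=1}^k(M_i-\Int R_i),\qquad V\cong Z-\coprod_{i=1}^k\Int(\Sigma_i\times D^2),$$
where the gluing respects the projections to $\Sigma_i$, and the symplectic form equals $\omega_i$ on $M_i-\Int R_i$. This fixes $R$ and $V$.

Let $M_{i,d}$ be the $d$-fold cyclic cover of $M_i$ defined by $\varphi_i$. It is connected because $\varphi_i$ is onto. Using one lift of each $R_i$, set
$$S_d=V\cup\coprod_{i=1}^k(M_{i,d}-\Int R_i).$$
The form on $V$ and the pull-backs of the $\omega_i$ make $S_d$ a closed connected symplectic manifold.

\begin{lem}\label{structure}
We have $b_2^+(S_d)\geq b_1(S_d)+3$, and
$$X_d^*\cong S_d\ \#\ dN\ \#\ d(k-1)(S^1\times S^3).$$
Moreover there are matching closed 2-forms $\rho$ and $\rho^*$ such that $[\rho]=a$, and $a_d:=[\rho_d]$ is a mock monopole class of $X_d^*$ for every $d$.
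\end{lem}
\begin{proof}
By the additivity of $\chi$ and $\tau$,
$$(\chi+\tau)(S_d)=8+\sum_{i=1}^k\big(d(\chi+\tau)(M_i)-2\chi(\Sigma_i)\big)\geq8.$$
Since $\chi+\tau=2(1-b_1+b_2^+)$, the first assertion follows.

The manifold $X_d^*$ is obtained from $S_d$ by removing $kd$ balls and attaching $d$ copies of the $k$-times punctured $N$. As $S_d$ is connected, each copy contributes one summand $N$ and $k-1$ summands $S^1\times S^3$. So $X_d^*=S_d\#N_d$, where $N_d=dN\#d(k-1)(S^1\times S^3)$ has $b_2^+=0$. The copies of $\s_N$ give a Spin$^c$ structure $\s_{N_d}$ with $c_1^2(\s_{N_d})=-b_2(N_d)$.

On the $M_i$ and on $S_1$, choose compatible almost complex structures and unitary connections on the anticanonical bundles which agree on each $M_i-\Int R_i$. Choose also a unitary connection on the determinant bundle of $\s_N$. Take all the connections flat near the punctures. Their Chern forms, extended by zero over the necks, are matching closed forms $\rho$ and $\rho^*$ with $[\rho]=a$. On each piece of $X_d^*$ cut out by the neck spheres, $\rho_d$ is a Chern form of $S_d$ or of $\s_N$. Since $H^1(S^3)=0$, this gives $a_d=c_1(S_d)+c_1(\s_{N_d})$. Now apply Lemma \ref{absorb} and Theorem \ref{lebrun}.
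\end{proof}

\begin{lem}\label{extend}
Every closed 2-form $\eta$ on $X$ matches a closed 2-form $\eta^*$ on $X^*$.
\end{lem}
\begin{proof}
It is enough that the class of $\eta|_{\partial V}$ lie in the image of $H^2(V;\R)$. This class comes from $H^2(R;\R)$, so on $\partial R_i=\Sigma_i\times S^1$ it is $\int_{\Sigma_i}\eta$ times the pull-back of the generator of $H^2(\Sigma_i)$. The Poincar\'e dual in $Z$ of $\sum_i(\int_{\Sigma_i}\eta)[D_i]$ restricts to a class on $V$ with these boundary values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symp}]
Let $g$ be any metric on $X$, and put $\Lambda=\|a^+\|^2$. We may assume $\Lambda>0$. Choose a matching metric $g^*$ on $X^*$, and give $X_d^*$ the metric $g_d$. By Lemma \ref{structure} and (\ref{count}),
\begin{equation}\label{upstairs}
\begin{aligned}
32\pi^2\|a_d^+\|^2&\leq d\int_Xs_-^2\,d\mu+O(1),\\
72\pi^2\|a_d^+\|^2&\leq d\int_X(s-\sqrt6|W_+|)^2d\mu+O(1).
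\end{aligned}
\end{equation}
So it suffices to show that
\begin{equation}\label{liminf}
\liminf_{d\to\infty}\frac{\|a_d^+\|^2}{d}\geq\Lambda.
\end{equation}

Applying (\ref{count}) to $\rho\wedge\rho$ gives $a_d^2=O(d)$. Together with (\ref{upstairs}), this yields
$$\|a_d^-\|^2=\|a_d^+\|^2-a_d^2=O(d).$$
Let $\eta$ be the self-dual harmonic form $a^+$ on $(X,g)$, take $\eta^*$ from Lemma \ref{extend}, and put $h_d=[\eta_d]$. The projection onto harmonic forms commutes with the Hodge star and does not increase $L^2$-norms, and $\eta_d$ is self-dual outside $V$. Hence
$$\|h_d^-\|^2\leq\int_V|\eta^*|^2d\mu=O(1),\qquad\|h_d^+\|^2\leq\int_{X_d^*}|\eta_d|^2d\mu=d\Lambda+O(1).$$
Finally, (\ref{count}) applied to $\rho\wedge\eta$ gives $a_d\cdot h_d=d\Lambda+O(1)$. Therefore
\begin{align*}
d\Lambda+O(1)&\leq\|a_d^+\|\,\|h_d^+\|+\|a_d^-\|\,\|h_d^-\|\\
&\leq\|a_d^+\|\sqrt{d\Lambda+O(1)}+O(\sqrt d),
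\end{align*}
and (\ref{liminf}) follows on dividing by $d$.
\end{proof}

\begin{rmk}
The terms $O(1)$ depend on $g$ in a way that we cannot control, which is why $d$ must tend to infinity for each metric separately. A simply connected summand with $b_2^+>0$ would lift to $d$ separate summands, and joining all of them would cause an error of order $d$.
\end{rmk}

\section{Examples of $(M,\omega)$ of Theorem \ref{symp}}

If a K\"ahler surface fibers over a curve of positive genus, a regular fiber is an obvious candidate for $\Sigma$. Many irregular surfaces have no such fibration. However a holomorphic 1-form can be perturbed to have rational periods, as in Tischler's theorem \cite{Tis}, and the resulting fibers are still symplectic.

\begin{thm}\label{kahler}
Every irregular compact K\"ahler surface $(M,\omega)$ of nonnegative Kodaira dimension is admissible.
\end{thm}
\begin{proof}
By the classification of surfaces \cite{BHPV}, $\chi+\tau=4\chi(\mathcal O_M)\geq0$.

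Since $b_1(M)>0$, there is a holomorphic 1-form $\alpha\neq0$, and it is closed. Its zero set $\Delta$ is a finite, possibly empty, union of points and compact curves. On $M-\Delta$ we have
\begin{equation}\label{positive}
\omega\wedge\operatorname{Re}\alpha\wedge\operatorname{Im}\alpha=\tfrac i2\,\omega\wedge\alpha\wedge\bar\alpha>0.
\end{equation}
Let $U$ be an open neighborhood of $\Delta$ which deformation retracts to $\Delta$, and let $U'$ be a smaller one with closure in $U$. The group $H_1(U)$ is generated by piecewise smooth loops in $\Delta$, along which $\alpha$ vanishes. So the classes of $\operatorname{Re}\alpha$ and $\operatorname{Im}\alpha$ lie in
$$H=\ker\big(H^1(M;\R)\to H^1(U;\R)\big).$$

The subspace $H$ is defined over $\Q$, and has a basis represented by closed forms vanishing on $U'$. Adding small linear combinations of these forms to $\operatorname{Re}\alpha$ and $\operatorname{Im}\alpha$, we obtain closed forms $\theta_1$ and $\theta_2$ with rational periods. Nothing has changed on $U'$, and (\ref{positive}) is an open condition on the compact set $M-U'$. Thus we may arrange that
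\begin{equation}\label{positive2}
\omega\wedge\theta_1\wedge\theta_2>0\quad\text{on }M-\Delta.
\end{equation}

Take an integer $n>0$ such that $n\theta_1$ and $n\theta_2$ have integral periods, and integrate them to a smooth map $f:M\to\R^2/\Z^2$. Its critical set is exactly $\Delta$. The set $f(M-\Delta)$ is open, so by Sard's theorem it contains a regular value. Let $\Sigma$ be a component of the corresponding fiber. It is a closed surface with trivial normal bundle and tangent planes $\ker\theta_1\cap\ker\theta_2$, and it is symplectic by (\ref{positive2}). Integrating (\ref{positive2}) shows that $[\theta_1]\neq0$. A primitive integral class proportional to $[\theta_1]$ gives a surjection $\varphi:\pi_1(M)\to\Z$ vanishing on $\pi_1(\Sigma)$.

It remains to see that $\Sigma$ is not a sphere. By McDuff's theorem \cite{Mc}, a closed symplectic 4-manifold with a symplectic sphere of square zero is a blow-up of $\mathbb CP_2$ or of an $S^2$-bundle over a surface. Such a manifold has a metric of positive scalar curvature, whereas a K\"ahler surface of nonnegative Kodaira dimension has none \cite{L2}.
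\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{covers}(2) to irregular finite covers of the $M_i$ and the trivial cover of $N$. The resulting cover is a connected sum of irregular K\"ahler surfaces of nonnegative Kodaira dimension, copies of $N$, and copies of $S^1\times S^3$. Collecting the last two kinds of summands into a new $N$, we see that the given class pulls back to a class of the same form. By Lemma \ref{covers}(1) we may therefore assume that each $M_i$ is irregular.

If $\omega_i$ is a K\"ahler form, then $(M_i,\omega_i)$ is admissible by Theorem \ref{kahler}. So is $(M_i,-\omega_i)$, which has the same orientation and the opposite first Chern class. Theorem \ref{symp} now applies to every choice of signs.
\end{proof}

\section{Yamabe invariants and Einstein metrics}

For a closed 4-manifold $X$ put $I(X)=\inf_g\int_Xs_g^2\,d\mu_g$. We recall three facts.
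\begin{itemize}
\item[(a)] $I(X)=(\min\{Y(X),0\})^2$; see \cite{L2}.
\item[(b)] $I(X_1\#X_2)\leq I(X_1)+I(X_2)$; see \cite{Kob,IL}.
\item[(c)] $I(M)=32\pi^2c(M)$ for every compact complex surface $M$ not of class VII; see \cite{L1,L2,AL}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{yamabe}]
Let $X=M_1\#\cdots\#M_k\#N$. By (a), (b) and (c), $I(X)\leq32\pi^2\sum c(M_i)$. Since $\sum c(M_i)>0$, it remains to prove that
\begin{equation}\label{lower}
\int_Xs^2d\mu\geq32\pi^2\sum_{i=1}^kc(M_i)
\end{equation}
for every metric. For this we assume of $N$ only that $b_2^+(N)=0$. Moving the summands $\overline{\mathbb CP}_2$ into $N$, we may then take each $M_i$ to be minimal.

Suppose first that each $M_i$ is K\"ahler of nonnegative Kodaira dimension, so that $c(M_i)=c_1^2(M_i)$. Then (\ref{lower}) follows from Theorem \ref{main} and Lemma \ref{average}, with $u=\sum c_1(M_i)$ and $e=c_1(\s_N)$.

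By the classification \cite{BHPV}, any other $M_i$ is either a $\mathbb CP_1$-bundle over a curve of positive genus, or an elliptic surface with odd $b_1$ and nonnegative Kodaira dimension. In the first case it has a finite cover $S^2\times\Sigma$. In the second it has a finite cover $S^1\times Q$, where $Q$ is an oriented circle bundle over $\Sigma$ \cite{Wall,AL}. In both cases $\Sigma$ is a closed oriented surface of positive genus. Both sides of (\ref{lower}) are multiplied by the degree under the covers of Lemma \ref{covers}(2). So we may assume that every $M_i$ is a minimal surface as in Theorem \ref{kahler}, or one of these two products. We treat the former summands as in Section \ref{sec:sums}, and extend $\varphi$, $R$ and $V$ over the products as follows.

On $S^2\times\Sigma$, let $\varphi$ be any surjection to $\Z$. Add a copy of $S^2\times D^2$ to $R$, and add $D^3\times S^1$ to $V$. The $d$-fold cover is $S^2\times\Sigma'$ for a surface $\Sigma'$, and the replacement turns it into the boundary of $D^3\times(\Sigma'-\Int D^2)$. This is a connected sum of copies of $S^1\times S^3$.

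On $S^1\times Q$, let $\varphi$ be induced by the projection to $S^1$, and add a copy of $[0,1]\times Q$ to $R$. Let $n$ be the absolute value of the Euler number of $Q$. Give $\Sigma\times T^2$ a form of type (\ref{form}), and blow up $n$ points of $\Sigma\times\{0\}$. The boundary of a thin tubular neighborhood of the proper transform is a copy of $Q$ which misses the symplectic torus $\gamma\times\{y=\frac12\}$. When forming $Z$, include this manifold by summing along that torus and one more fiber of the $K3$ surface. This leaves $\chi+\tau$ unchanged. When forming $V$, remove also the interior of a collar $[0,1]\times Q$ of this copy of $Q$. The $d$-fold cover of $S^1\times Q$, with one lift of $(0,1)\times Q$ deleted, is again the product of an interval and $Q$. Gluing it to $V$ just restores the collar.

As in Lemma \ref{structure}, we obtain $X_d^*\cong S_d\#N_d$, where $b_2^+(N_d)=0$ and $S_d$ is symplectic with $b_2^+(S_d)\geq b_1(S_d)+3$. Moreover
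$$c_1^2(S_d)=(2\chi+3\tau)(S_d)=d\sum c(M_i)+O(1).$$
Choose a metric on $X^*$ matching the given one. Lemma \ref{absorb}, Theorem \ref{lebrun}, Lemma \ref{average} and (\ref{count}) give
$$d\int_Xs^2d\mu+O(1)\geq32\pi^2c_1^2(S_d),$$
and (\ref{lower}) follows as $d\to\infty$.
\end{proof}

For products of surfaces, orientations play no role.

\begin{cor}
Let $F_i$ and $F_i'$, $1\leq i\leq k$, be closed connected surfaces of negative Euler characteristic, orientable or not. Then any connected sum $X$ of the $k$ products $F_i\times F_i'$ has
$$Y(X)=-8\pi\Big(\sum_{i=1}^k\chi(F_i)\chi(F_i')\Big)^{1/2}.$$
\end{cor}
\begin{proof}
Put $m=\sum\chi(F_i)\chi(F_i')$. The product of hyperbolic metrics on $F_i\times F_i'$ has $\int s^2d\mu=64\pi^2\chi(F_i)\chi(F_i')$, so $I(X)\leq64\pi^2m$ by (b). By Lemma \ref{covers}(2), $X$ has an oriented cover $\tilde X$, of degree $n$ say, which is a connected sum of products of orientable surfaces and copies of $S^1\times S^3$. With either orientation, each such product is a minimal irregular surface of general type with $c_1^2=2\chi$. Hence $nI(X)\geq I(\tilde X)=64\pi^2nm$ by Theorem \ref{yamabe}.
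\end{proof}

The estimate (\ref{E2}) extends the obstruction to Einstein metrics of \cite{IL}.

\begin{cor}
Let $M_i$ and $N$ be as in Theorem \ref{main}, with each $M_i$ minimal. If
$$4k-(2\chi+3\tau)(N)>\frac13\sum_{i=1}^kc_1^2(M_i),$$
then $X=M_1\#\cdots\#M_k\#N$ admits no Einstein metric.
\end{cor}
\begin{proof}
By the Cauchy-Schwarz inequality, $(s-\sqrt6|W_+|)^2\leq27\big(\frac{s^2}{24}+2|W_+|^2\big)$. For an Einstein metric, the Gauss-Bonnet and signature formulas, Theorem \ref{main} and Lemma \ref{average} therefore give
$$(2\chi+3\tau)(X)=\frac1{4\pi^2}\int_X\Big(\frac{s^2}{24}+2|W_+|^2\Big)d\mu\geq\frac23\sum_{i=1}^kc_1^2(M_i).$$
The left side equals $\sum c_1^2(M_i)+(2\chi+3\tau)(N)-4k$, contrary to the hypothesis.
\end{proof}

\begin{rmk}
A product of two curves of genus 2 has $c_1^2=8$. So the connected sum of $k\geq4$ copies has no Einstein metric, although it has $\tau=0$ and $\chi=2k+2$, and thus satisfies the strict Hitchin-Thorpe inequality.
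\end{rmk}

\section{Surfaces of minimal genus}

So far the summands $S^1\times S^3$ of $X_d^*$ have been merely harmless. They now supply the missing $k-1$ in the adjunction inequality, because the lift of a connected surface must run over almost all of them. We use the following special case of an inequality of Ozsv\'ath and Szab\'o.

\begin{thm}[{\cite[Section 1]{OS}}]\label{OSineq}
Let $W$ be a closed oriented 4-manifold with $b_2^+(W)>1$, and $F\subset W$ a closed connected oriented embedded surface of positive genus with $F\cdot F\geq0$. Suppose that $H_1(F;\Z)$ has a symplectic basis $\{A_j,B_j\}$ such that $A_1,\dots,A_r$ vanish in $H_1(W;\Q)$. Suppose also that
$$SW_{W,\s}(\beta_1\wedge\cdots\wedge\beta_m)\neq0$$
for classes $\beta_j\in H_1(W;\Z)$, the first $r$ of which come from $H_1(F;\Z)$. Then
$$2g(F)-2\geq F\cdot F+|\langle c_1(\s),[F]\rangle|+2r.$$
\end{thm}

We also need the standard gluing formula for $W=S\#m(S^1\times S^3)$, where $S$ is symplectic with $b_2^+(S)>1$ and $\s$ extends its canonical Spin$^c$ structure (see \cite[Section 2]{OS} and \cite{S3}). For long necks, the moduli space is the product of the moduli space of $S$, a finite set with signed count $\pm1$, and the $m$-torus of flat connections on $m(S^1\times S^3)$. Consequently
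\begin{equation}\label{SWsum}
SW_{W,\s}(\beta_1\wedge\cdots\wedge\beta_m)\neq0
\end{equation}
whenever the $\beta_j$ project to a basis of $H_1(W;\Q)/H_1(S;\Q)$.

\begin{proof}[Proof of Theorem \ref{thom}]
Apply the construction of Section \ref{sec:sums} with K\"ahler forms $\omega_i$ and $N=S^4$. Then
$$X_d^*\cong S_d\#d(k-1)(S^1\times S^3).$$

Let $F\subset X$ be the given surface. After an isotopy, $F$ is transverse to the $k$ neck spheres, and meets each $R_i$ in finitely many disks $\{q\}\times D^2$ with $q$ outside the annulus around $\gamma_i$. Replacing each such disk by the punctured torus $\{q\}\times(T^2-\Int D^2)\subset V$ gives a closed oriented surface $F^*\subset X^*$. Let $F_d\subset X_d$ be the preimage of $F$, and let $F_d^*\subset X_d^*$ be the result of the same replacement. The Euler numbers of the tangent and normal bundles are integrals of curvature forms. So the count (\ref{count}), applied to surfaces, gives
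\begin{equation}\label{surfcount}
\begin{aligned}
\chi(F_d^*)&=d\,\chi(F)+O(1),\\
F_d^*\cdot F_d^*&=d\,\textstyle\sum_iC_i\cdot C_i+O(1),\\
\langle a_d,[F_d^*]\rangle&=d\,\textstyle\sum_i\langle c_1(M_i),[C_i]\rangle+O(1).
\end{aligned}
\end{equation}
Let $r_d$ be the rank of the map $H_1(F_d^*;\Q)\to H_1(X_d^*;\Q)/H_1(S_d;\Q)$. Equivalently, it is the rank of the map which assigns to a loop in $F_d^*$ its intersection numbers with the $kd$ neck spheres.

\begin{lem}\label{rank}
For every sufficiently large prime $d$, the surface $F_d^*$ is connected of positive genus, and $r_d\geq(k-1)(d-1)$.
\end{lem}
\begin{proof}
Write $\varphi_i=[\operatorname{Re}\alpha]$ for a holomorphic 1-form $\alpha$ on $M_i$, and put $\psi_i=[\operatorname{Im}\alpha]$. The class $\varphi_i\cup\psi_i$ is of type $(1,1)$, has square zero, and is nonzero by (\ref{positive}). Since $C_i\cdot C_i>0$, the Hodge index theorem gives $\langle\varphi_i\cup\psi_i,[C_i]\rangle\neq0$.

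Represent $\varphi_i$ and $\psi_i$ by closed forms vanishing near the ball removed from $M_i$. Their product has nonzero integral over the part of $F$ lying in the punctured $M_i$, hence over some component $P_i$ of that part. By Stokes' theorem the first form cannot be exact on $P_i$. So $\varphi$ is nonzero on $\pi_1(P_i)$, and for every large prime $d$ the preimage $P_{i,d}\subset X_d$ of $P_i$ is connected. It follows that $F_d$ is connected of positive genus, and then so is $F_d^*$.

We may now assume $k\geq2$. For $2\leq i\leq k$, choose a path $\ell_i$ in $F$ from the interior of $P_1$ to the interior of $P_i$, and lift it to the infinite cyclic cover defined by $\varphi$. Let $t$ generate the deck group. For $2\leq j\leq k$, record the intersection numbers of this lift with the lifts of the $j$-th neck sphere, cooriented toward $M_j$, as a Laurent polynomial $x_{ij}(t)\in\Z[t^{\pm1}]$. Then $x_{ij}(1)=\delta_{ij}$, so $\det(x_{ij})$ takes the value 1 at $t=1$. It is therefore not divisible by the irreducible polynomial $1+t+\cdots+t^{d-1}$, whose value there is $d$. Hence the matrix $(x_{ij})$ is invertible over $\Q[\Z_d]=\Q[t]/(t^d-1)$.

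In $F_d$, a lift of $\ell_i$ and the reverse of its translate by $t$ can be joined into a loop by paths inside $P_{1,d}$ and $P_{i,d}$, which meet no neck. This loop has intersection vector $\big((1-t)x_{ij}\big)_{2\leq j\leq k}$. The vectors of these loops and of their translates span $(1-t)\,\Q[\Z_d]^{k-1}$, which has dimension $(k-1)(d-1)$. All the loops can be pushed off the disks $F_d\cap R$, and then they lie in $F_d^*$.
\end{proof}

Each neck sphere meets $F_d^*$ in a 1-cycle. These cycles are pairwise disjoint, and they are null-homologous in $X_d^*$ because they lie in 3-spheres. The intersection number of a loop in $F_d^*$ with a neck sphere equals its intersection number in $F_d^*$ with the corresponding cycle. So the cycles span an isotropic subspace of $H_1(F_d^*;\Q)$ of dimension $r_d$, which vanishes in $H_1(X_d^*;\Q)$. A basis $A_1,\dots,A_{r_d}$ of its integral points extends to a symplectic basis of $H_1(F_d^*;\Z)$.

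By the definition of $r_d$, we can choose the classes $\beta_j$ in (\ref{SWsum}) so that the first $r_d$ come from $F_d^*$. By (\ref{surfcount}), $F_d^*\cdot F_d^*>0$ for large $d$. Thus Theorem \ref{OSineq} and Lemma \ref{rank} give
$$-\chi(F_d^*)\geq F_d^*\cdot F_d^*+|\langle a_d,[F_d^*]\rangle|+2(k-1)(d-1)$$
for all large primes $d$. Divide by $d$ and let $d\to\infty$. By (\ref{surfcount}) and the adjunction formula for the curves $C_i$,
\begin{align*}
2g(F)-2&\geq\sum_{i=1}^k\big(C_i\cdot C_i-\langle c_1(M_i),[C_i]\rangle\big)+2(k-1)\\
&=\sum_{i=1}^k\big(2g(C_i)-2\big)+2(k-1).
\end{align*}
Hence $g(F)\geq g(C_1)+\cdots+g(C_k)$.
\end{proof}

\end{document}
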